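# Torsion, non-separatedness and the Larsen–Lunts question in the Grothendieck ring of varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field of characteristic zero we prove three results about the Grothendieck ring of varieties. It has torsion of every order, and it is not reduced. Its localization at the Lefschetz class does not inject into the completed ring used in motivic integration. Finally, there are connected smooth projective fourfolds that have the same class and are not birational.

## 1. Introduction

Let $k$ be a field of characteristic zero. Write $\mathcal K_k=K_0(\mathrm{Var}_k)$, $\mathbb L=[\mathbb A^1]$ and $\mathcal M_k=\mathcal K_k[\mathbb L^{-1}]$. Let $\mathrm{Fil}^m\subset\mathcal M_k$ be spanned by the classes $[X]\mathbb L^{-i}$ with $\dim X-i\le -m$. Motivic integrals take values in the completion $\widehat{\mathcal M}_k$ for this filtration. The Grothendieck ring of stacks is obtained from $\mathcal M_k$ by inverting all $\mathbb L^i-1$ [Ek, Theorem 1.2]. Thus there are ring homomorphisms
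$$\mathcal K_k\longrightarrow\mathcal M_k\longrightarrow K_0(\mathrm{Stck}_k)\longrightarrow\widehat{\mathcal M}_k .$$

We answer three questions about these rings.

1. Does $\mathcal K_k$ have additive torsion? See [LSZ, Question 1.2(c)].
2. Is $\mathcal M_k\to\widehat{\mathcal M}_k$ injective? This question goes back to the foundations of motivic integration [DL].
3. Are connected smooth projective varieties with the same class birational? This is the form of the Larsen–Lunts question posed in [LSZ, Question 1.2(a)].

**Previous results.** Poonen [Po] found zero divisors in $\mathcal K_k$, and Ekedahl [Ek] found zero divisors in $\widehat{\mathcal M}_{\mathbb C}$. Borisov [Bo] proved that $\mathbb L$ is a zero divisor, so $\mathcal K_{\mathbb C}\to\mathcal M_{\mathbb C}$ is not injective. He also found *non-projective* varieties that have equal classes and are not birational. Lin and Shinder [LS1] found differences of genus one curves that are killed by $\mathbb L$.

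In the other direction, Larsen and Lunts [LL] proved that connected smooth projective varieties with equal classes are *stably* birational. Lin, Shinder and Zimmermann [LSZ] showed that the truncated group $K_0(\mathrm{Var}^{\le2}_k)$ is torsion-free and that Question 3 has a positive answer in that group. To my knowledge all three questions were open for the full ring.

**Theorem A.** *Every finite abelian group embeds in the additive group of $\mathcal K_k$, and $\mathcal K_k$ contains nonzero nilpotent elements. The same holds for $\mathcal M_k$, $K_0(\mathrm{Stck}_k)$ and $\widehat{\mathcal M}_k$.*

**Theorem B.** *Consider the smooth projective curves*
$$C: y^2=x^6+10x^4+25x^2+28,$$
$$E_1: y^2=x^3+10x^2+25x+28,\qquad E_2: y^2=28x^3+25x^2+10x+1,$$
*and put $\alpha=[C]+[\mathbb P^1]-[E_1]-[E_2]\in\mathcal K_k$. Then $\mathbb L^m\alpha\ne0$ for all $m\ge0$, but*
$$\mathbb L(\mathbb L-1)^2(\mathbb L^2-1)^2(\mathbb L^3-1)^2(\mathbb L^4-1)(\mathbb L^6-1)\,\alpha=0. \tag{1}$$
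*So $\alpha$ is nonzero in $\mathcal M_k$ and zero in $K_0(\mathrm{Stck}_k)$ and $\widehat{\mathcal M}_k$. In particular $\bigcap_m\mathrm{Fil}^m\neq0$.*

**Theorem C.** *There are smooth projective geometrically connected fourfolds $X_1,X_2$ over $\mathbb Q$ such that $[X_1]=[X_2]$ in $\mathcal K_{\mathbb Q}$, while $X_1$ and $X_2$ are not birational over any extension of $\mathbb Q$.*

**Method.** Non-isomorphic $G$-sets can have isomorphic integral permutation modules, a phenomenon studied by Dress [Dr]. Twisting the corresponding torus by a Galois cover gives a relation in $\mathcal K_k$ (§2). For abelian varieties with complex multiplication, a combination of these relations is divisible by $n$, and this produces torsion. We detect the torsion with ideal classes, following ideas of Poonen and Ekedahl (§3).

Theorem B uses the same kind of relation, together with an invariant valued in the Witt group of $\mathbb Q$ that is discontinuous for the dimension filtration (§4). Theorem C is independent of the other two. It combines results of [LS1] and [LSZ] with the stably rational surfaces of [BCSS] (§5).

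**Two standard facts.** First, by Bittner [Bi], $\mathcal K_{\mathbb C}$ is generated by smooth projective varieties subject to $[\emptyset]=0$ and
$$[\mathrm{Bl}_ZX]-[X]=[\mathbb P(N_{Z/X})]-[Z]. \tag{2}$$

Second, all our examples are defined over $\mathbb Q$. An identity in $\mathcal K_k$, a membership in $\mathrm{Fil}^m$, or a birational map over $k$ descends to a finitely generated subfield of $k$, and such a field embeds in $\mathbb C$. It therefore suffices to prove all non-vanishing and non-birationality statements over $\mathbb C$.

## 2. Relations from tori

Let $G$ be a finite group and $\Omega(G)$ its Burnside ring. The marks $\varphi_H([U])=|U^H|$, for $H\le G$, are ring homomorphisms $\Omega(G)\to\mathbb Z$, and they are jointly injective. We extend them $\mathbb Z[t]$-linearly to $\Omega(G)[t]$.

For a quasi-projective $G$-variety $X$ over $k$, define an additive map
$$\rho_X:\Omega(G)[t]\to\mathcal K_k,\qquad [U]t^i\mapsto[(X\times U)/G]\,\mathbb L^i .$$
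Thus $\rho_X([G/H])=[X/H]$. The next lemma is a relative form of Rökaeus's computation of the class of a quasi-split torus [Rö].

**Lemma 2.1.** *For every finite $G$-set $U$ there is $f_U\in\Omega(G)[t]$ such that:*

1. *$\varphi_H(f_U)=\prod_{O\in U/H}(t^{|O|}-1)$ for all $H\le G$;*
2. *$[(X\times\mathbb G_m^U)/G]=\rho_X(f_U)$ whenever $G$ acts freely on $X$.*

*Proof.* We use induction on $|U|$, for all groups at once. Put
$$f_U=t^{|U|}-\sum_V\mathrm{Ind}_{G_V}^Gf_V,$$
where $V$ runs over representatives of the $G$-orbits of proper subsets of $U$, and $G_V$ is the stabilizer of $V$.

By induction, $\varphi_H$ sends the sum to $\sum_V\prod_{O\in V/H}(t^{|O|}-1)$, where $V$ now runs over all $H$-stable proper subsets. Including the term $V=U$ would give $\prod_{O\in U/H}t^{|O|}=t^{|U|}$. This proves the first assertion.

For the second, $(X\times\mathbb A^U)/G$ is a vector bundle over $X/G$, so its class is $\rho_X(t^{|U|})$. Stratify $\mathbb A^U$ by the set $V$ of nonzero coordinates. The resulting strata of the quotient are the varieties $(X\times\mathbb G_m^V)/G_V$, and induction finishes the proof. ∎

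**Proposition 2.2.** *Let $S,T$ be finite $G$-sets and $\theta=[S]-[T]$. Assume that:*

- *(a) $\mathbb Z[S]\cong\mathbb Z[T]$ as $G$-modules;*
- *(b) $\varphi_H(\theta)=0$ for every proper subgroup $H$;*
- *(c) the coefficient of $[G/1]$ in $\theta$ is $1$.*

*Then the polynomial*
$$F(t)=\frac1{\varphi_G(\theta)}\Big(\prod_{O\in S/G}(t^{|O|}-1)-\prod_{O\in T/G}(t^{|O|}-1)\Big)$$
*has integer coefficients, and $F(\mathbb L)\rho_X(\theta)=0$ whenever $G$ acts freely on $X$.*

*Proof.* Conditions (b) and (c) give $\varphi_G(\theta)\neq0$. By (b), $S\cong T$ as $H$-sets for every proper subgroup $H$. Hence $f_S-f_T$ and $F(t)\theta$ have the same marks, so they are equal. Comparing coefficients of $[G/1]$ gives $F\in\mathbb Z[t]$.

By (a), the tori $\mathbb G_m^S$ and $\mathbb G_m^T$ are $G$-equivariantly isomorphic. Lemma 2.1 therefore gives $\rho_X(f_S-f_T)=0$. ∎

For a prime $p$, let $G_p=(\mathbb Z/p)^2$. Let $S_p$ be the union of one free orbit and $p$ fixed points. Let $T_p=\bigsqcup_H G_p/H$, where $H$ runs over the $p+1$ subgroups of order $p$. The element $\theta_p=[S_p]-[T_p]$ has mark $p$ at $G_p$ and mark $0$ at every proper subgroup.

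**Lemma 2.3.** *Let $p\ne q$ be primes and $G=G_p\times G_q$. The $G$-sets*
$$S=(S_p\times S_q)\sqcup(T_p\times T_q),\qquad T=(S_p\times T_q)\sqcup(T_p\times S_q)$$
*satisfy (a)–(c), with $\theta=\theta_p\theta_q$. The associated polynomial $F_{p,q}$ satisfies $F_{p,q}(t)\equiv-t\pmod{t^2}$.*

*Proof.* Every subgroup of $G$ is a product of subgroups of the two factors. This gives (b), (c) and $\varphi_G(\theta)=pq$. Both $S$ and $T$ have $2(p+1)(q+1)$ orbits, which is an even number. They have $pq$ and $0$ fixed points respectively. This gives the congruence.

The ring $\mathbb Z[1/p][G_p]$ is the product of $\mathbb Z[1/p]$ and $p+1$ copies of $\mathbb Z[1/p,\zeta_p]$. The module $\mathbb Z[1/p][G_p/H]$ is the product of the factors on which $H$ acts trivially. Counting factors gives $\mathbb Z[1/p][S_p]\cong\mathbb Z[1/p][T_p]$.

Clearing denominators, we get a two-term complex of $G_p$-modules $\mathbb Z[S_p]\to\mathbb Z[T_p]$ that is contractible after inverting $p$. Its tensor product with the analogous complex for $q$ is exact after inverting either $p$ or $q$. Hence it is exact:
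$$0\to\mathbb Z[S_p\times S_q]\to\mathbb Z[T]\to\mathbb Z[T_p\times T_q]\to0 .$$
This sequence splits, because Shapiro's lemma gives $\mathrm{Ext}^1_G(\mathbb Z[U],\mathbb Z[V])=H^1(G,\mathbb Z[U\times V])=0$ for all finite $G$-sets $U,V$. This proves (a). ∎

## 3. Proof of Theorem A

Fix an integer $n\ge4$.

### 3.1. A CM field

**Lemma 3.1.** *There is a CM field $K\supset\mu_{2n}$ with a primitive CM type $\Phi$ and prime ideals $\mathfrak p,\mathfrak q$ such that:*

- *their residue fields are $\mathbb F_{p^2}$ and $\mathbb F_{q^2}$, where $p\ne q$ are primes congruent to $-1$ modulo $2n$;*
- *they have the same class $\tau\in\mathrm{Cl}(K)$, and $n$ divides the order of $\tau$.*

*Proof.* Choose distinct primes $r_1,r_2\equiv1\pmod{2n}$, and let $K_i\subset\mathbb Q(\zeta_{r_i})$ be the subfield of degree $2n$. The field $K'=\mathbb Q(\zeta_{2n})K_1K_2$ has Galois group
$$(\mathbb Z/2n)^\times\times\mathbb Z/2n\times\mathbb Z/2n .$$
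Let $K$ be the fixed field of $\delta=(1;1,1)$. It is abelian over $\mathbb Q$ and contains $\mu_{2n}$, so it is a CM field.

Every inertia group of $K'/\mathbb Q$ lies in one of the three factors, so it meets $\langle\delta\rangle$ trivially. Thus $K'$ lies in the Hilbert class field $H$ of $K$. The field $H$ is Galois over $\mathbb Q$. Lift $(-1;1,1)$ to $g\in\mathrm{Gal}(H/\mathbb Q)$.

By Chebotarev's theorem, there are primes of $H$ with Frobenius $g$ above two distinct odd unramified primes $p,q$. Then $p\equiv q\equiv-1\pmod{2n}$. Let $\mathfrak p,\mathfrak q$ be the primes of $K$ below the chosen primes of $H$. Since $g|_K$ has order $2$, both have residue degree $2$ and Artin symbol $g^2$. The restriction of $g^2$ to $K'$ is $\delta^2$, which has order $n$.

Finally, $[K:\mathbb Q]=2d$ with $d=n\,|(\mathbb Z/2n)^\times|\ge16$. There are $2^d$ CM types, and an imprimitive one is stable under some $1\ne\sigma\in\mathrm{Gal}(K/\mathbb Q)$. Complex conjugation stabilizes no type. Any other $\sigma\ne1$ permutes the $d$ conjugate pairs of embeddings without fixed points, so it stabilizes at most $2^{d/2}$ types. Since $2d\cdot2^{d/2}<2^d$, a primitive type exists. ∎

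Write $\mathcal O=\mathcal O_K$, $\mathrm{Cl}=\mathrm{Cl}(K)$ and $F=F_{p,q}$. For a full $\mathbb Z$-lattice $\Lambda\subset K$, let $A_\Lambda=\mathbb C^\Phi/\Phi(\Lambda)$. By the theory of complex multiplication [Sh], these are simple abelian varieties, and
$$\mathrm{Hom}(A_\Lambda,A_{\Lambda'})=\{a\in K:a\Lambda\subset\Lambda'\}. \tag{3}$$
They are defined over $\overline{\mathbb Q}$, together with their homomorphisms and torsion points.

Let $\mathcal D$ be the free abelian group on the lattices in $K$ modulo scaling by $K^\times$. It contains the group ring $\mathbb Z[\mathrm{Cl}]$ as a subgroup. Define additive maps
$$A:\mathcal D\to\mathcal K_{\overline{\mathbb Q}},\quad[\Lambda]\mapsto[A_\Lambda],\qquad\qquad \pi:\mathcal D\to\mathbb Z[\mathrm{Cl}],\quad[\Lambda]\mapsto[\mathcal O\Lambda].$$

### 3.2. Dividing a relation by $n$

**Lemma 3.2.** *For every fractional ideal $\mathfrak a$ there is $w(\mathfrak a)\in\ker\pi$ such that*
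$$F(\mathbb L)\cdot A\big((\tau-1)^2[\mathfrak a]+n\,w(\mathfrak a)\big)=0 .$$

*Proof.* Let $M_{\mathfrak p}$ be the free abelian group on symbols $(\Lambda)$, one for each lattice with $\mathfrak{pa}\subset\Lambda\subset\mathfrak a$. Exactly $p+1$ of these lattices are strictly intermediate. Put
$$\vartheta_{\mathfrak p}=(\mathfrak{pa})+p\,(\mathfrak a)-\sum_{\mathfrak{pa}\subsetneq\Lambda\subsetneq\mathfrak a}(\Lambda),\qquad d_{\mathfrak p}=(\mathfrak{pa})-(\mathfrak a).$$
Make the same definitions for $\mathfrak q$. Define a bilinear product $M_{\mathfrak p}\times M_{\mathfrak q}\to\mathcal D$ by $(\Lambda)\cdot(\Lambda')=[\Lambda\cap\Lambda']$.

The group $\mathfrak a/\mathfrak{pqa}\cong G_p\times G_q$ acts freely by translations on $A_{\mathfrak{pqa}}$. The quotient by the subgroup $\Lambda/\mathfrak{pa}\times\Lambda'/\mathfrak{qa}$ is $A_{\Lambda\cap\Lambda'}$. So Proposition 2.2 and Lemma 2.3 give
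$$F(\mathbb L)\,A(\vartheta_{\mathfrak p}\cdot\vartheta_{\mathfrak q})=0 .$$

The group $\mu=\mu_{2n}/\{\pm1\}$, of order $n$, acts on $M_{\mathfrak p}$ and $M_{\mathfrak q}$. The strictly intermediate lattices for $\mathfrak p$ correspond to the $\mathbb F_p$-lines in $\mathfrak a/\mathfrak{pa}$, so they form a torsor under $\mathbb F_{p^2}^\times/\mathbb F_p^\times$. The group $\mu_{2n}$ injects into $\mathbb F_{p^2}^\times$, and $\gcd(2n,p-1)=2$. Hence $\mu$ permutes these lattices freely.

Put $N=\sum_{\zeta\in\mu}\zeta$. Put $e_{\mathfrak p}=\sum\big((\mathfrak a)-(\Lambda)\big)$, summed over representatives of the $\mu$-orbits of strictly intermediate lattices, and define $e_{\mathfrak q}$ likewise. Then
$$\vartheta_{\mathfrak p}=d_{\mathfrak p}+Ne_{\mathfrak p},\qquad\vartheta_{\mathfrak q}=d_{\mathfrak q}+Ne_{\mathfrak q}.$$
We have $(\zeta u)\cdot(\zeta v)=u\cdot v$ in $\mathcal D$, and the elements $d_{\mathfrak p}$ and $\vartheta_{\mathfrak q}$ are $\mu$-invariant. Therefore
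$$\vartheta_{\mathfrak p}\cdot\vartheta_{\mathfrak q}=d_{\mathfrak p}\cdot d_{\mathfrak q}+n\,w(\mathfrak a),\qquad w(\mathfrak a):=d_{\mathfrak p}\cdot e_{\mathfrak q}+e_{\mathfrak p}\cdot\vartheta_{\mathfrak q}.$$
Here $d_{\mathfrak p}\cdot d_{\mathfrak q}=[\mathfrak{pqa}]-[\mathfrak{pa}]-[\mathfrak{qa}]+[\mathfrak a]=(\tau-1)^2[\mathfrak a]$.

Localizing at each rational prime shows that $\mathcal O(\Lambda\cap\Lambda')=\mathcal O\Lambda\cap\mathcal O\Lambda'$. Also $\mathcal O\Lambda=\mathfrak a$ for every strictly intermediate $\Lambda$. So $\pi$ kills every product with a factor $e_{\mathfrak p}$ or $e_{\mathfrak q}$, and $\pi(w(\mathfrak a))=0$. ∎

Let $c\in\mathrm{Cl}$ be a power of $\tau$ of order exactly $n$. In $\mathbb Z[\mathrm{Cl}]$ we have
$$0=c^n-1=n(c-1)+\tbinom n2(c-1)^2+\dots+(c-1)^n. \tag{4}$$
Thus $n(c-1)$ is divisible by $(c-1)^2$, hence by $(\tau-1)^2$. Write
$$n(c-1)=(\tau-1)^2\sum_i m_i[\mathfrak a_i],\qquad m_i\in\mathbb Z,$$
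and define
$$x=(c-1)+\sum_i m_i\,w(\mathfrak a_i)\in\mathcal D,\qquad y_0=F(\mathbb L)A(x)\in\mathcal K_{\overline{\mathbb Q}} .$$
Then $nx=\sum_i m_i\big((\tau-1)^2[\mathfrak a_i]+n\,w(\mathfrak a_i)\big)$. Lemma 3.2 gives
$$n\,y_0=0,\qquad\pi(x)=c-1. \tag{5}$$

**Lemma 3.3.** *If $n=5$, the choices can be made so that $y_0$ is nilpotent.*

*Proof.* Since $(c-1)^2$ divides $5(c-1)$, the element $(c-1)^3$ divides $10(c-1)^2$. By (4), it then divides $5(c-1)$. So we may write
$$5(c-1)=(\tau-1)^2(c-1)\sum_i m_i[\mathfrak b_i].$$

Let $R$ be the order $\mathbb Z+pq\,\mathcal O$. All lattices in the proof of Lemma 3.2 are $R$-modules. The map $\mathrm{Pic}(R)\to\mathrm{Cl}$ is a surjection of finite abelian groups. Hence $c$ lifts to the class of an invertible $R$-ideal $I$ whose order $m$ is a power of $5$.

Multiplication by $I$ is a bijection on $R$-lattices that respects inclusions, intersections and scaling. We may therefore take $w(I\mathfrak b_i)=I\,w(\mathfrak b_i)$. With these choices,
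$$x=Iz-z,\qquad z=[\mathcal O]+\sum_i m_i\,w(\mathfrak b_i).$$

Finitely generated projective modules over the one-dimensional noetherian domain $R$ are determined by rank and determinant. So $I^{\oplus m}\cong R^{\oplus m}$, and hence $(I\Lambda)^{\oplus m}\cong\Lambda^{\oplus m}$ for every $R$-lattice $\Lambda$. This isomorphism is given by a matrix in $\mathrm{GL}_m(K)$, so $A_{I\Lambda}^m\cong A_\Lambda^m$.

The $m$-th power map is additive modulo $5$. It follows that $A(x)^m\in5\mathcal K_{\overline{\mathbb Q}}$. Since $5y_0=0$, we get $y_0^{m+1}=0$. ∎

### 3.3. Descent to $\mathbb Q$

Choose a Galois number field $k'\subset\mathbb C$ and $k'$-models of the varieties $A_\Lambda$ occurring in $A(x)$. After enlarging $k'$, we have $ny_0=0$ in $\mathcal K_{k'}$. If $n=5$, we also arrange that $y_0$ is nilpotent in $\mathcal K_{k'}$.

Take a prime $\ell$ that splits completely in $k'$. Take an elliptic curve $E/k'$ whose $j$-invariant has negative valuation at exactly one prime above $\ell$. Then $E$ has no complex multiplication. Potentially good reduction at a given place is invariant under isogeny, so $E$ is not geometrically isogenous to $\sigma E$ for any $1\ne\sigma\in\mathrm{Gal}(k'/\mathbb Q)$.

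Let $\mathrm{Tr}:\mathcal K_{k'}\to\mathcal K_{\mathbb Q}$ be the map that regards a $k'$-variety as a $\mathbb Q$-variety. It is $\mathcal K_{\mathbb Q}$-linear, and $\mathrm{Tr}(u)_{k'}=\sum_\sigma\sigma u$. Put
$$y=\mathrm{Tr}([E]\,y_0)\in\mathcal K_{\mathbb Q}.$$
Then $ny=0$. If $n=5$, then $y_{k'}$ is a sum of nilpotents, so $y^{r+1}=\mathrm{Tr}([E]\,y_0\,y_{k'}^r)=0$ for large $r$.

### 3.4. Non-vanishing

Consider the integral Hodge structure $W=H^1(A_{\mathcal O},\mathbb Z)\otimes H^1(E,\mathbb Z)$, on which $\mathcal O$ acts. For a smooth projective complex variety $X$ and $j\in\mathbb Z$, put
$$N_j(X)=\mathrm{Hom}_{\mathrm{Hodge}}\big(W(-j),\,H^{2j+2}(X,\mathbb Z)/\mathrm{torsion}\big).$$
This is a finitely generated projective $\mathcal O$-module. Let $s_j(X)\in\mathrm{Cl}$ be the class of its determinant.

The blow-up and projective bundle formulas give isomorphisms of integral Hodge structures
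$$H^i(\mathrm{Bl}_ZX)\oplus H^i(Z)\cong H^i(X)\oplus H^i(\mathbb P(N_{Z/X})).$$
So $s_j$ respects (2) and defines a group homomorphism $\mathcal K_{\mathbb C}\to\mathrm{Cl}$. These homomorphisms have three properties:

- $s_j(\mathbb Lu)=s_{j-1}(u)$, by the Künneth formula for $X\times\mathbb P^1$.
- $s_j$ is trivial for $j<0$. For $j=-1$ this holds because $\mathrm{Hom}(A_{\mathcal O},E)=0$.
- $s_j(X)$ is trivial for $j\ge\dim X$.

Consequently $s_j$ extends to $\mathcal M_{\mathbb C}$ and is trivial on $\mathrm{Fil}^m$ for $m\ge-j$. So it extends to $\widehat{\mathcal M}_{\mathbb C}$.

We now compute $N_0(\sigma A_\Lambda\times\sigma E)$. The Hodge group of a CM abelian variety is a torus. The Hodge group of $E$ is $\mathrm{SL}_2$, and that of $E\times\sigma E$ is $\mathrm{SL}_2\times\mathrm{SL}_2$ for $\sigma\neq1$. Passing to derived groups, the Hodge group of $A_{\mathcal O}\times E\times\sigma A_\Lambda\times\sigma E$ therefore contains a copy of $\mathrm{SL}_2$ that acts in the standard way on $H^1(E)$. This copy acts trivially on the cohomology of the CM factors, and also on that of $\sigma E$ if $\sigma\ne1$.

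Morphisms of Hodge structures commute with this group. Hence $N_0(\sigma A_\Lambda\times\sigma E)=0$ for $\sigma\ne1$. For $\sigma=1$, every element of $N_0$ has the form $h\otimes\mathrm{id}$, where $h:H^1(A_{\mathcal O},\mathbb Z)\to H^1(A_\Lambda,\mathbb Z)$ is a Hodge morphism. By (3),
$$N_0(A_\Lambda\times E)\cong\mathrm{Hom}(A_\Lambda,A_{\mathcal O})=(\mathcal O\Lambda)^{-1}.$$

We have $y_{\mathbb C}=F(\mathbb L)\,u$ with $u=\sum_\sigma\sigma([E]A(x))$. The computation above and (5) give $s_0(u)=c^{-1}$. Since $F\equiv-t\pmod{t^2}$, we conclude that
$$s_1(y)=c,\qquad s_j(y)=1\quad\text{for } j\le0.$$

Suppose $\sum_{i\ge0}b_i\mathbb L^iy=0$ is a finite relation in $\widehat{\mathcal M}_{\mathbb C}$, with $b_i\in\mathbb Z/n$ not all zero. Let $i$ be minimal with $b_i\neq0$. Applying $s_{i+1}$ gives $c^{b_i}=1$, which is impossible because $c$ has order $n$.

So $y,\mathbb Ly,\mathbb L^2y,\dots$ freely generate a $\mathbb Z/n$-module in each of the four rings. Every finite abelian group embeds in such a module for some $n\ge4$. For $n=5$, the element $y$ is a nonzero nilpotent. This proves Theorem A. ∎

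## 4. Proof of Theorem B

### 4.1. The relation

Let $G=\mathfrak S_3\times\langle z\rangle$, where $z$ has order $2$. Let $r,s\in\mathfrak S_3$ have orders $3$ and $2$. Regard the sets $S_2,T_2$ of §2 as $G$-sets through $G/\langle r\rangle\cong(\mathbb Z/2)^2$. Let $U=G/\langle s,z\rangle$, and put
$$S=(U\times S_2)\sqcup T_2,\qquad T=(U\times T_2)\sqcup S_2 .$$
Then $\theta=([U]-1)\theta_2$. If $H_1,H_2,H_3$ are the subgroups of index $2$, the orbit decompositions are
$$[S]=[G/1]+2[G/\langle s,z\rangle]+[G/H_1]+[G/H_2]+[G/H_3],$$
$$[T]=[G/\langle s\rangle]+[G/\langle sz\rangle]+[G/\langle z\rangle]+[G/\langle r\rangle]+2[G/G].$$

Hoshi and Yamasaki proved that $\mathbb Z[S]\cong\mathbb Z[T]$ for exactly these sets [HY, Proposition 6.7]. This is condition (a) of Proposition 2.2, and (c) is visible above. For (b), a proper subgroup with nonzero mark on $\theta_2$ surjects onto $G/\langle r\rangle$. It is therefore a Sylow $2$-subgroup, and it has exactly one fixed point on $U$.

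We have $\varphi_G(\theta)=-2$, so
$$\begin{aligned}-F(t)&=\tfrac12\big[(t^{12}-1)(t^3-1)^2(t^2-1)^3-(t^6-1)^3(t^4-1)(t-1)^2\big]\\&=t(t-1)^2(t^2-1)^2(t^3-1)^2(t^4-1)(t^6-1).\end{aligned}$$
After removing common factors, the second equality reduces to $(t^4-t^2+1)-(t^2-t+1)^2=2t(t-1)^2$.

The equation of the genus two curve $C$ can be written $y^2=(x^2+3)^3+(x^2-1)^2$. The group $G$ acts faithfully on $C$ over $\mathbb Q$ by
$$z(x,y)=(x,-y),\qquad s(x,y)=(-x,y),\qquad r(x,y)=\Big(\frac{x-3}{x+1},\frac{-8y}{(x+1)^3}\Big).$$
We have $C/\langle s\rangle=E_1$ via $(x^2,y)$, and $C/\langle sz\rangle=E_2$ via $(x^{-2},yx^{-3})$.

The automorphism $r$ fixes the four points $(\pm\sqrt{-3},\pm4)$, so $C/\langle r\rangle$ has genus $0$. The curve $C$ has the rational point $(1,8)$. Hence $C/H\cong\mathbb P^1_{\mathbb Q}$ whenever $H$ contains $r$ or $z$. It follows that $\rho_C(\theta)=\alpha$.

Proposition 2.2 applies to the open subset of $C$ where $G$ acts freely. To prove (1), it remains to show that the other points contribute zero to $\rho_C(\theta)$.

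Let $I\ne1$ be a subgroup with normalizer $N$, and let $C_I$ be the locus with stabilizer exactly $I$. The stratum $G\cdot C_I$ contributes
$$[(C_I\times (S/I))/N]-[(C_I\times (T/I))/N].$$
It suffices to show that $S/I\cong T/I$ as $N$-sets. If $N\ne G$, this follows from (b). If $N=G$, then $I$ is normal, so it contains $r$ or $z$. In the first case we use $S/\langle r\rangle\cong S_2\sqcup T_2\cong T/\langle r\rangle$. In the second case, $z$ acts trivially on $U$ and $S_2/\langle z\rangle\cong T_2/\langle z\rangle$, so $S/\langle z\rangle\cong T/\langle z\rangle$. This proves (1).

### 4.2. An invariant in the Witt group

The following invariant is an analogue of the signature. Like the Clemens–Griffiths obstruction [CG], it uses the intersection form on middle cohomology.

Since $j(E_1)=-15625/28$ is not an integer, the Hodge structure $V=H^1(E_1(\mathbb C),\mathbb Q)$ has endomorphism ring $\mathbb Q$. For a connected smooth projective complex variety $X$ of odd dimension $d=2j+1$, put
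$$Q(X)=\mathrm{Hom}_{\mathrm{Hodge}}\big(V(-j),H^d(X,\mathbb Q)\big).$$
Every Hodge pairing $V\otimes V\to\mathbb Q(-1)$ is a multiple of the cup product. So the formula
$$\int_Xf(u)\cup g(v)=b(f,g)\int_{E_1}u\cup v$$
defines a bilinear form $b$ on $Q(X)$. It is symmetric because both cup products are alternating. It is nondegenerate by Poincaré duality and the semisimplicity of polarizable Hodge structures.

Let $\omega(X)$ be the class of $(Q(X),b)$ in the Witt group $W(\mathbb Q)$. Put $\omega(X)=0$ if $\dim X$ is even, and extend $\omega$ additively to disjoint unions.

**Proposition 4.1.** *The invariant $\omega$ defines a group homomorphism $\mathcal K_{\mathbb C}\to W(\mathbb Q)$ with $\omega(\mathbb Lu)=-\omega(u)$.*

*Proof.* We use the following observation. Let $Q_0\oplus\dots\oplus Q_{m-1}$ be a quadratic space in which $Q_i$ and $Q_{i'}$ are orthogonal for $i+i'<m-1$ and perfectly paired for $i+i'=m-1$. Reduce by the isotropic subspace $\bigoplus_{2i<m-1}Q_i$. This shows that the Witt class is $0$ for $m$ even, and is the class of $Q_{(m-1)/2}$ for $m$ odd.

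Let $P\to Z$ be the projectivization of a vector bundle of rank $e$, and let $h=c_1(\mathcal O_P(1))$. Then $H^*(P)=\bigoplus_{i=0}^{e-1}h^iH^*(Z)$. For $a\in H^*(Z)$, the integral $\int_Ph^ia$ is $0$ if $i<e-1$ and is $\int_Za$ if $i=e-1$. The observation, with $m=e$, gives
$$\omega(P)=\begin{cases}\omega(Z)&e\text{ odd},\\0&e\text{ even}.\end{cases}$$

Now let $Z\subset X$ be smooth of codimension $e$, with exceptional divisor $\iota:P\hookrightarrow\mathrm{Bl}_ZX$. There is an orthogonal decomposition
$$H^*(\mathrm{Bl}_ZX)=H^*(X)\perp\bigoplus_{i=0}^{e-2}\iota_*\big(h^iH^*(Z)\big),\qquad\int\iota_*a\cup\iota_*a'=-\int_Ph\,a\,a'.$$
The observation, with $m=e-1$, gives
$$\omega(\mathrm{Bl}_ZX)-\omega(X)=\begin{cases}0&e\text{ odd},\\-\omega(Z)&e\text{ even}.\end{cases}$$

Both formulas hold trivially when the varieties on the left have even dimension. Together they show that $\omega$ respects (2). The first also gives $\omega(Z\times\mathbb P^1)=0$, so $\omega(\mathbb Lu)=-\omega(u)$. ∎

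We compute $\omega(\alpha)$. Clearly $Q(\mathbb P^1)=0$ and $Q(E_1)=\langle1\rangle$. The two eigenspaces of $s$ on $H^1(C)$ are orthogonal. They are the pullbacks of $H^1(E_1)$ and $H^1(E_2)$ under maps of degree $2$. Hence
$$Q(C)\cong\langle2\rangle\otimes\big(\langle1\rangle\perp Q(E_2)\big),$$
and this space has dimension $1$ or $2$.

Since $C/\langle r\rangle$ is rational, $r$ acts on $Q(C)$ as an isometry of order $3$ without nonzero fixed vectors. So $Q(C)$ has dimension $2$ and is a scalar multiple of the norm form $\langle1,3\rangle$ of $\mathbb Q(\zeta_3)$. Comparing discriminants gives $Q(E_2)\cong\langle3\rangle$. Therefore
$$\omega(\alpha)=\langle2,6\rangle-\langle1,3\rangle .$$

The form $x^2+3y^2$ does not represent $2$ over $\mathbb Q_3$. So these two binary forms are not isometric, and $\omega(\alpha)\neq0$ by Witt cancellation. Thus $\omega(\mathbb L^m\alpha)=(-1)^m\omega(\alpha)\ne0$ for every $m$. The remaining assertions of Theorem B follow because the coefficient of $\alpha$ in (1) is invertible in $K_0(\mathrm{Stck}_k)$. ∎

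## 5. Proof of Theorem C

### 5.1. Three known results

Let $\kappa$ be a field of characteristic zero. Let $P\in\kappa[x]$ be a monic cubic with Galois group $\mathfrak S_3$ and discriminant $a$. Let $\Sigma_P$ be the Châtelet surface, that is, the standard smooth projective model of $y^2-az^2=P(x)$.

The surface $\Sigma_P$ is a conic bundle over $\mathbb P^1$ with four geometric singular fibres, lying over $\infty$ and the roots of $P$. The components of these fibres are $y=\pm\sqrt a\,z$. Since $a$ is not a square in $\kappa[x]/(P)$, the bundle is relatively minimal. It has Picard rank $2$ and $K^2=4$, so $\Sigma_P$ is a minimal surface [Is, Theorem 4].

We use the following results.

**(I)** [BCSS] The variety $\Sigma_P\times\mathbb P^3$ is $\kappa$-rational.

**(II)** [LSZ, Proposition 4.4] Consider a birational map between minimal geometrically rational surfaces over $\kappa$ with $K^2\le4$ and equal Picard ranks. In any factorization, the disjoint union of the blown-up centres is isomorphic to the disjoint union of the blown-down centres.

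**(III)** ([LS1, §3.3], improving [SZ]) If $Y$ is a smooth projective genus one curve over $\kappa$ with a divisor of degree $5$, then $\mathbb L[Y]=\mathbb L[\mathrm{Pic}^2Y]$ in $\mathcal K_\kappa$.

The identity (III) comes from an isomorphism $\mathrm{Bl}_YQ\cong\mathrm{Bl}_{\mathrm{Pic}^2Y}\mathbb P^3$, where $Q$ is a smooth quadric threefold. This quadric contains a line over an extension of odd degree. It is therefore split by Springer's theorem, and $[Q]=[\mathbb P^3]$.

**Lemma 5.1.** *If $\Sigma_P$ and $\Sigma_{P'}$ are $\kappa$-birational, then the discriminants of $P$ and $P'$ agree modulo squares.*

*Proof.* By (II) and the blow-up formula, the two geometric Néron–Severi groups are isomorphic as rational Galois representations. Let $\chi$ be the quadratic character attached to $a$. The description of the singular fibres gives
$$\mathrm{NS}(\Sigma_{P,\bar\kappa})_{\mathbb Q}\cong\mathbb Q^2\oplus\big(\chi\otimes(\mathbb Q\oplus\mathbb Q[\text{roots of }P])\big).$$
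The only nontrivial one-dimensional constituent is $\chi$, so the representation determines $\chi$. ∎

### 5.2. The construction

We construct one surface with two genus one fibrations over the same curve, whose fibres are related by (III). The idea of spreading (III) over a base also appears in [LS2].

**The base curve.** Let $\Gamma=\langle g,\gamma\mid g^5=\gamma^4=1,\ \gamma g\gamma^{-1}=g^3\rangle$. Choose a smooth projective geometrically connected curve $D/\mathbb Q$ with a free $\Gamma$-action.

Such a curve exists by the Godeaux–Serre construction. Take a rational representation $V$ such that $\Gamma$ acts freely on $\mathbb P(V)$ outside a subset of codimension at least $2$. Then take the preimage of a general linear curve section of $\mathbb P(V)/\Gamma$.

Since $\Gamma$ is nonabelian, $D/\Gamma$ has genus at least $2$. So does its cover $B=D/\langle g\rangle$.

**The elliptic surfaces.** Let $\ell$ be a prime of good reduction for the Jacobian of $D$. The elliptic curve
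$$E:\ y^2+(1-\ell)xy-\ell y=x^3-\ell x^2$$
has the rational point $e=(0,0)$ of order $5$, and it has multiplicative reduction at $\ell$. Hence $\mathrm{Aut}(E_{\mathbb C},0)=\{\pm1\}$, and every morphism $D_{\mathbb C}\to E_{\mathbb C}$ is constant.

For $i=1,2$, let $Y_i$ be the quotient of $D\times E$ by the automorphism $(d,\xi)\mapsto(gd,\xi+ie)$. The projection $f_i:Y_i\to B$ is a torsor under $E$, and the class of $Y_2$ is twice the class of $Y_1$.

The automorphism $\gamma\times\mathrm{id}$ conjugates $(g,+e)$ to $(g^3,+e)$, whose square is $(g,+2e)$. Therefore
$$Y_1\cong Y_2\quad\text{as varieties over }\mathbb Q. \tag{6}$$

On the other hand, *$Y_1$ and $Y_2$ are not isomorphic over $B_{\mathbb C}$*. Such an isomorphism would pull back to an automorphism $(d,\xi)\mapsto(d,\pm\xi+h(d))$ of $D\times E$ intertwining the two actions. The morphism $h$ is constant, so this would force $\pm e=2e$, which is false.

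**The Châtelet surface.** We choose a cubic $P$ over $\mathbb Q(B)$, with discriminant $a$, that has the following property:

$(*)$ The Galois group of $P$ over $\mathbb C(B)$ is $\mathfrak S_3$, and $\phi^*a/a$ is not a square in $\mathbb C(B)$ for any $1\ne\phi\in\mathrm{Aut}(B_{\mathbb C})$.

The group $\mathrm{Aut}(B_{\mathbb C})$ is finite. The functions in $\mathbb Q(B)$ fixed by a given $\phi\ne1$ form a proper $\mathbb Q$-subspace. So there is a nonconstant $v\in\mathbb Q(B)$ fixed by no $\phi\ne1$. For $\lambda\in\mathbb Q$, put
$$u=v-\lambda,\qquad P=x^3+ux+u,\qquad a=-u^2(4u+27).$$

For all but finitely many $\lambda$, two conditions hold. The zeros of $u$ and of $4u+27$ are simple. Moreover, $v(\phi(b))\notin\{v(b),\infty\}$ for each zero $b$ of $4u+27$ and each $\phi\ne1$.

Fix such a $\lambda$. Then $P$ is Eisenstein at a zero of $u$, so it is irreducible over $\mathbb C(B)$. The function $a$ has odd order at $b$ and even order at every $\phi(b)$ with $\phi\neq1$. This proves $(*)$.

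**The fourfolds.** Let $\mathcal S$ be a smooth projective geometrically integral threefold over $\mathbb Q$, with a morphism to $B$ whose generic fibre is $\Sigma_P$. Define
$$X_i=\mathcal S\times_BY_i,\qquad i=1,2.$$
The morphism $X_i\to\mathcal S$ is smooth and projective with geometrically connected fibres. So $X_i$ is a smooth projective geometrically connected fourfold.

### 5.3. The classes are equal

We work in the relative Grothendieck ring $K_0(\mathrm{Var}_B)$, whose product is the fibre product over $B$.

For every scheme point $b\in B$, the fibre $Y_{1,b}$ contains the degree $5$ divisor $(D_b\times\langle e\rangle)/\langle g\rangle$. Also $Y_{2,b}\cong\mathrm{Pic}^2(Y_{1,b})$, since its torsor class is twice that of $Y_{1,b}$.

Apply (III) at the generic point of $B$, and spread the identity out over a dense open subset. Then apply (III) at each of the finitely many remaining points. This gives
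$$\mathbb L\,([Y_1]-[Y_2])=0\quad\text{in }K_0(\mathrm{Var}_B).$$

By (I), $\mathcal S\times\mathbb P^3$ and $B\times\mathbb P^5$ are birational over $B$. Apply weak factorization over $\mathbb Q$ [AKMW]. All intermediate varieties map to $B$, because a rational map from a smooth variety to a smooth projective curve of positive genus is a morphism. Each smooth blow-up changes the class in $K_0(\mathrm{Var}_B)$ by a multiple of $\mathbb L$. Hence $[\mathcal S]\equiv1\pmod{\mathbb L}$, and
$$[X_1]-[X_2]=[\mathcal S]\,([Y_1]-[Y_2])=[Y_1]-[Y_2]\quad\text{in }K_0(\mathrm{Var}_B).$$
Forgetting the maps to $B$ and using (6), we obtain $[X_1]=[X_2]$ in $\mathcal K_{\mathbb Q}$.

### 5.4. The fourfolds are not birational

Work over $\mathbb C$, and suppose that there is a birational map $X_1\dashrightarrow X_2$.

The general fibres of $X_i\to Y_i$ are rational surfaces, while $Y_i$ contains no rational curve. So the map induces a birational map $\psi:Y_1\dashrightarrow Y_2$. This is an isomorphism, again because the $Y_i$ contain no rational curves.

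Since $B$ has genus at least $2$, both $\psi$ and $\psi^{-1}$ send elliptic fibres to elliptic fibres. Thus $f_2\psi=\phi f_1$ for some $\phi\in\mathrm{Aut}(B_{\mathbb C})$. We have $\phi\ne1$, because $Y_1$ and $Y_2$ are not isomorphic over $B_{\mathbb C}$.

Let $\kappa=\mathbb C(Y_1)$, and embed $\mathbb C(B)$ in $\kappa$ by $f_1^*$. The subfield $\mathbb C(B)$ is algebraically closed in $\kappa$, so $P$ and $\phi^*P$ still have Galois group $\mathfrak S_3$ over $\kappa$.

Restricting the birational map to the generic fibres over $Y_1\cong Y_2$ shows that $\Sigma_P$ and $\Sigma_{\phi^*P}$ are $\kappa$-birational. By Lemma 5.1, $\phi^*a/a$ is a square in $\kappa$, hence in $\mathbb C(B)$. This contradicts $(*)$ and proves Theorem C. ∎
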